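\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\bb}{\mathbf b}\newcommand{\bh}{\mathbf h}
\newcommand{\id}{\mathrm{id}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{{\sl The optimal arithmetic condition in KAM theory\\ for contact Hamiltonian systems}}
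\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every finite dimension, we determine the frequencies for which the Legendrian torus of an analytic contact Hamiltonian family persists with its prescribed flow. The condition is that a convex body survive a sequence of cuts made in the directions of the small divisors. It coincides with the Bruno condition for two frequencies and is strictly weaker for three or more. When it holds, persistence is uniform through zero damping and the loss of analytic width is arbitrarily small. When it fails, persistence fails at every value of the damping. The same condition is necessary and sufficient for Kolmogorov's theorem and for the local analytic linearization of vector fields on the torus.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper identifies the frequencies for which the analytic KAM theorem holds for contact Hamiltonian systems. On $T^*\T^n\times\R$, with $\T^n=\R^n/2\pi\Z^n$ and $\alpha=dz-p\cdot dq$, a Hamiltonian $H$ generates the field $X_H$ given by
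\[
 \dot q=H_p,\quad \dot p=-H_q-pH_z,\quad \dot z=p\cdot H_p-H .
\]
We consider the family
\begin{equation}\label{eq:family}
 H=\xi\cdot p+\lambda z+R_0(q,p,z)+\varepsilon P(q,p,z)-e,
\end{equation}
where $R_0=O_2$, that is, $R_0$ vanishes to second order on $\{p=z=0\}$. Tong, Li and Zhao \cite[Theorem~2.1]{TLZ} proved the following for Diophantine $\omega$. If $\varepsilon$ is small, then $\xi$ and $e$ can be chosen so that $H$ has an invariant Legendrian torus whose flow is analytically conjugate to $\dot\theta=\omega$. Their estimates are uniform for bounded real $\lambda$.

We replace the Diophantine hypothesis by a necessary and sufficient one. Write $|k|_B=\sup_{y\in B}k\cdot y$. Start at an integer time $t_0$ with a closed ball $B_{t_0}\subset\R^n$ centered at the origin, and set
\begin{equation}\label{eq:cuts}
 B_{t+1}=\bigl\{y\in B_t:\ k\cdot y\leqslant |k|_{B_t}-1
 \text{ whenever } k\in\Z^n\setminus\{0\},\ |k\cdot\omega|<e^{-t}\bigr\}.
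\end{equation}
We call $\omega$ \emph{admissible} if, for every positive radius of the ball, there is a $t_0$ for which no $B_t$ is empty. Theorem~\ref{thm:main} proves persistence for admissible $\omega$. Theorem~\ref{thm:converse} shows that it fails for every other nonresonant $\omega$.

The set $B_t$ describes the imaginary parts of the angles on which the KAM iteration is defined. The Bruno condition is what one obtains by requiring every $B_t$ to be a ball. For $n\geqslant3$ this is wasteful, since cuts in different directions need not add up.

\subsection{Relation to earlier work}

The normal form, the affine contact maps and the linear correction equations that we use are those of \cite{TLZ}. They rest on the modifying terms of Moser \cite{Moser}. For the conformally symplectic case see \cite{CCL}.

The Bruno condition is sufficient in the classical analytic problems \cite{Bruno,Russmann}. For two frequencies it is also necessary, by Yoccoz's theorem on circle diffeomorphisms \cite{Yoccoz95,Yoccoz02} and its Hamiltonian version due to Bounemoura \cite{Bounemoura}. For $n\geqslant3$, the necessary condition obtained in \cite{Bessi,Fayad,Bounemoura} is that of the linear problem, namely \eqref{eq:R} below. The optimal condition in these dimensions is stated as an open problem in \cite{CLGMM}.

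The closest work is that of Argentieri and Corsi \cite{AC}. They introduced a direction-dependent loss of analyticity for torus diffeomorphisms, proved linearization under a ``weak-Bryuno'' condition, and gave an example that is not Bruno. The idea behind \eqref{eq:cuts} and behind our example in Section~\ref{sec:bruno} is theirs, although we do not compare the two definitions in detail. They do not prove necessity, which is the main contribution here.

Our counterexample is built from high frequencies down to low ones, as is Yoccoz's. His one-dimensional gluing is replaced by a $\bar\partial$ argument, which combines Grauert's bumps \cite{Grauert}, H\"ormander's estimate \cite{Hormander}, and an escape function of the kind used in microlocal analysis. The passage to Kolmogorov's theorem follows \cite{Bounemoura,FGS}. We do not address the infinite-dimensional theorem of \cite{TLZ}.

\subsection{Proof outline and organization}

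Sufficiency comes from a Newton scheme on tubes over convex bodies. Each step removes the modes with moderate divisors, and a cut makes the other modes small.

For necessity, we group the very small divisors into widely separated clusters. For one cluster we construct a model field whose linearization has positive coefficients. We then show that every field close to $\omega$ on the cut tube is conjugate to a field close to the model on the uncut tube. If $\omega$ is not admissible, iterating this extension gives an analytic field whose linearization is analytic on no strip.

Section~\ref{sec:main} states the results and Section~\ref{sec:kam} proves persistence. Section~\ref{sec:clusters} selects the clusters, Section~\ref{sec:extension} proves the extension, and Section~\ref{sec:necessity} completes the proof of necessity. Section~\ref{sec:bruno} compares admissibility with the Bruno condition.

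\section{Analytic framework and main theorems}\label{sec:main}

\subsection{Notation and fixed data}

Let $n\geqslant2$ and assume $k\cdot\omega\ne0$ for all $k\in\Z^n\setminus\{0\}$. Norms of vectors are Euclidean, and $\BB_s$ is the closed ball of radius $s$. For $B\subset\R^n$ put
\[
 \T_B=\{\theta\in\C^n/2\pi\Z^n:\im\theta\in\operatorname{int}B\},\quad
 \T^n_s=\T_{\BB_s},\quad D_{s,r}=\T^n_s\times\{|(p,z)|<r\}.
\]
A holomorphic map is \emph{real} if it is real at real points. We write $\av f$ for the angular average, $D_\omega=\omega\cdot D$, $\psi^*Y=(D\psi)^{-1}Y\circ\psi$ and $[X,u]=Du\,X-DX\,u$. If $B$ is convex and symmetric, the Fourier coefficients of a holomorphic $f$ satisfy
\begin{equation}\label{eq:fourier}
 |f_k|\leqslant e^{-|k|_B}\sup_{\T_B}|f|.
\end{equation}
All conjugacies of $\T^n$ are homotopic to the identity.

\subsection{The arithmetic condition}

Let $\cR_t=\{k\in\Z^n\setminus\{0\}:|k\cdot\omega|<e^{-t}\}$.

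\begin{definition}\label{def:adm}
The vector $\omega$ is admissible if for every $\delta>0$ there are an integer $t_0$ and seminorms $\delta|\cdot|\geqslant N_{t_0}\geqslant N_{t_0+1}\geqslant\cdots$ on $\R^n$ such that
\begin{equation}\label{eq:adm}
 N_{t+1}(k)\leqslant N_t(k)-1,\quad k\in\cR_t,\quad t\geqslant t_0.
\end{equation}
\end{definition}

This agrees with the definition in the introduction. If the sets \eqref{eq:cuts} are nonempty, their support functions are such seminorms. Conversely, if $B_{t_0}=\BB_\delta$, induction shows that $B_t$ contains the convex set with support function $N_t$.

Summing \eqref{eq:adm} gives $\log(1/|k\cdot\omega|)\leqslant\delta|k|+t_0$. Hence admissibility implies
\begin{equation}\label{eq:R}
 \log^+(1/|k\cdot\omega|)=o(|k|)\quad(|k|\to\infty).
\end{equation}

\begin{proposition}\label{prop:bruno}
Every Bruno vector is admissible. For $n=2$ the converse holds. For every $n\geqslant3$ there are admissible vectors that are not Bruno.
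\end{proposition}

\subsection{The persistence theorem and its converse}

A triple $(Q,\rho,U)$ of functions of $q$ defines the affine contact map
\begin{equation}\label{eq:affine}
 \Phi(q,p,z)=\bigl(Q,\ DQ^{-T}[\rho p+DU+zD\rho],\ U+\rho z\bigr),\quad \Phi^*\alpha=\rho\alpha .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\omega$ be admissible, and let $0<s_*<s_0$ and $r_0,\Lambda,M>0$ be arbitrary. There are $\varepsilon_*,C>0$ with the following property. Let $R_0=O_2$ and $P$ be real, holomorphic and bounded by $M$ on $D_{s_0,r_0}$, and let $|\lambda|\leqslant\Lambda$, $|\varepsilon|<\varepsilon_*$. Then there are $\xi\in\R^n$, $e,\beta\in\R$ and a real holomorphic embedding $\Phi:D_{s_*,r_0/2}\to D_{s_0,r_0}$ of the form \eqref{eq:affine} such that \eqref{eq:family} satisfies
\[
 \rho^{-1}H\circ\Phi=\omega\cdot p+\beta z+O_2,
\]
\[
 |\xi-\omega|+|e|+|\beta-\lambda|+\|\Phi-\id\|_{C^2}+\|\rho-1\|_{C^2}\leqslant C|\varepsilon|.
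\]
The map $K=\Phi(\cdot,0,0)$ parameterizes an invariant Legendrian graph, with $X_H\circ K=DK\,\omega$ and $\beta=\av{H_z\circ K}$. The parameters and the embedding depend continuously on $(\lambda,\varepsilon,R_0,P)$.
\end{theorem}

\begin{theorem}\label{thm:converse}
Suppose that $\omega$ is not admissible. There is $s>0$ such that, for every small $\varepsilon>0$, there are a real holomorphic field $X$ on $\T^n_s$ and a $C^\infty$ diffeomorphism $\Theta$ of $\T^n$ with
\[
 \sup_{\T^n_s}|X-\omega|<\varepsilon,\quad \|\Theta-\id\|_{C^1}<\varepsilon,\quad \Theta^*X=\omega,
\]
and $\Theta$ is not analytic. For no $c\in\R^n$ does the equation $(X+c)\circ Q=DQ\,\omega$ have an analytic solution $Q$ homotopic to the identity.

In particular, for $H=\xi\cdot p+\lambda z+(X-\omega)\cdot p-e$, no choice of $\xi,e,\lambda$ gives an invariant graph with flow analytically conjugate to $\omega$.
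\end{theorem}

\begin{corollary}\label{cor:equiv}
The following are equivalent.
\begin{enumerate}
\item[(i)] The vector $\omega$ is admissible.
\item[(ii)] For all $s_0,r_0,\Lambda,M$, the conclusion of Theorem~\ref{thm:main} holds for some $s_*>0$.
\item[(iii)] For every $s>0$ and every real holomorphic field $X$ close enough to $\omega$ on $\T^n_s$, some $X+c$ is analytically conjugate to $\omega$.
\item[(iv)] Let $s,r>0$, and let $H_0(p)$ be real and holomorphic for $|p|<r$, with $DH_0(0)=\omega$ and $\det D^2H_0(0)\ne0$. Then every real holomorphic Hamiltonian close enough to $H_0$ on $\T^n_s\times\{|p|<r\}$ has an analytic invariant Lagrangian graph with flow analytically conjugate to $\omega$.
\end{enumerate}
\end{corollary}

\begin{remark}
In Theorem~\ref{thm:converse} the width $s$ depends on $\omega$. The zero section stays invariant when $e=0$, and what is lost is the analytic conjugacy. The thresholds in (ii) depend on $P$ only through $M$, as in \cite{TLZ}. Remark~\ref{rem:generic} shows that the converse remains true if they may depend on $P$ itself.
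\end{remark}

\section{A quantitative KAM step and convergence}\label{sec:kam}

Put $\Phi^\sharp H=\rho^{-1}H\circ\Phi$. Then $\Phi^*X_H=X_{\Phi^\sharp H}$, and $\Phi\circ\Phi_1$ has the triple
\begin{equation}\label{eq:comp}
 \bigl(Q\circ Q_1,\ (\rho\circ Q_1)\rho_1,\ (\rho\circ Q_1)U_1+U\circ Q_1\bigr).
\end{equation}

\subsection{The domains}

Let $d=(s_0-s_*)/4$ and take the seminorms of Definition~\ref{def:adm} with $\delta=d/60$. Set $t_j=(3/2)^jt_*$ for $j\geqslant-1$, and $\varsigma_j=2^{-j-2}d$. For $j\geqslant0$ define symmetric convex bodies by
\[
 |k|_{B_j}=60N_{\lfloor t_{j-1}\rfloor}(k)+(s_*+d+4\varsigma_j)|k|,\quad
 |k|_{B_j^-}=|k|_{B_j}-\varsigma_j|k|.
\]
They lie between $\BB_{s_*+d}$ and $\BB_{s_*+3d}$, and $B_{j+1}+\BB_{\varsigma_j}\subset B_j^-$. For large $t_*$ at least $t_j/4$ unit steps separate $\lfloor t_{j-1}\rfloor$ from $\lfloor t_j\rfloor$. Hence
\begin{equation}\label{eq:gain}
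 |k|_{B_{j+1}}\leqslant|k|_{B_j^-}-\varsigma_j|k|-15t_j,\quad k\in\cR_{t_j}.
\end{equation}
The constants in the step below do not depend on $j$ or $t_*$. We choose $t_*$ so large that each factor $C\varsigma_j^{-l}$ occurring there is at most $e^{t_j}$ for all $j$.

Let $Y$ be the $C^1$ norm of $(Q-\id,\rho-1,U)$ on $\T_{B_j}$. Suppose that $Y\leqslant Y_*$, a small constant, and that $|\xi-\omega|+|e|+|\beta-\lambda|\leqslant1$. Then $G=\Phi^\sharp H$ is uniformly bounded on $\T_{B_j}\times\{|(p,z)|<3r_0/4\}$. Write
\[
 G=\mathcal N+f+R,\quad \mathcal N=\omega\cdot p+\beta z,\quad R=O_2,
\]
with $f$ affine in $(p,z)$. Let $E$ be the sum of the suprema of the coefficients of $f$ on $\T_{B_j}$.

\subsection{The one-step lemma}

\begin{lemma}\label{lem:step}
If $E\leqslant e^{-16t_j}$, one can change $(\xi,e,\beta)$, and the triple in $C^1(\T_{B_{j+1}})$, by at most $e^{4t_j}E$, so that the new defect on $\T_{B_{j+1}}$ satisfies $E_+\leqslant e^{-8t_j}E$.
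\end{lemma}

\begin{proof}
Write $t=t_j$. For $F=u+v\cdot p+wz$, let $\Psi$ have the triple $(\id+v,1-w,-u)$. To first order in $F$, the function $\Psi^\sharp G-G$ equals
\[
 L_FG=v\cdot G_q-(Du+Dv^Tp+zDw+wp)\cdot G_p-(u+wz)G_z+wG .
\]
Let $S,\mathsf t,r_2$ be the values of $R_{pp},R_{pz},R_{zz}$ at $p=z=0$. They are uniformly bounded. The affine part of $L_F(\mathcal N+R)$ is $-\cL F$, where
\[
 \cL F=(D_\omega+\beta)u+(D_\omega v+SDu+\mathsf tu)\cdot p+(D_\omega w+\mathsf t\cdot Du+r_2u)z .
\]
Let $\Pi$ retain the modes with $|k\cdot\omega|\geqslant e^{-t}$. The operator $\cL$ is triangular, and $|\beta+ik\cdot\omega|\geqslant|k\cdot\omega|$. So for each affine $g$ there is a unique $F=\mathcal Sg$ with $\Pi F=F$ and $\Pi\cL F=\Pi g$. It satisfies
\[
 \|\mathcal Sg\|_{C^1(\T_{B_j^-})}\leqslant C\varsigma_j^{-l}e^{2t}\|g\|,
\]
where $l$ depends only on $n$ and $\|g\|$ is measured like $E$.

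Put $\mathcal Ag=\av{g-\cL\mathcal Sg}$. The average $\av{\cL\mathcal Sg}$ involves only $u$ and $Du$ on the real torus. By \eqref{eq:R} and the fixed margin $s_*$, we therefore have $|\mathcal Ag|\leqslant C\|g\|$. For $\mu=(\eta,\zeta,\beta')\in\R^{n+2}$ define the affine function
\[
 J\mu=\Phi^\sharp(\eta\cdot p-\zeta)-\beta'z .
\]
It differs from $\eta\cdot p-\zeta-\beta'z$ by at most $CY|\mu|$, and $\mathcal A$ fixes the latter function. Thus for small $Y_*$ the equation $\mathcal A(f+J\mu)=0$ has a unique solution, with $|\mu|\leqslant CE$.

Put $g=f+J\mu$ and $F=\mathcal Sg$, so that $\|F\|_{C^1}\leqslant e^{3t}E$. Replace $(\xi,e,\beta,\Phi)$ by $(\xi+\eta,e+\zeta,\beta+\beta',\Phi\circ\Psi)$. The new defect is
\[
 (g-\cL F)+L_F(g+\beta'z)+\text{the affine part of the Taylor remainder in }F .
\]
By Cauchy's estimate, the last two terms are at most $e^{7t}E^2$ on $\T_{B_{j+1}}$. The first term is at most $e^{4t}E$ on $\T_{B_j^-}$ and has modes only in $\cR_t$. By \eqref{eq:fourier} and \eqref{eq:gain}, it is at most $e^{-10t}E$ on $\T_{B_{j+1}}$. This proves the bound for $E_+$. The bound for the triple follows from \eqref{eq:comp} and Cauchy's estimate.
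\end{proof}

\subsection{Iteration and the limiting torus}

Start with $\Phi=\id$ and $(\xi,e,\beta)=(\omega,0,\lambda)$, so that $E_0\leqslant C|\varepsilon|$. Since $16t_{j+1}=24t_j$, the lemma gives $E_j\leqslant E_0e^{-16(t_j-t_0)}$ if $\varepsilon_*$ is small. The increments sum to $O(|\varepsilon|)$, so the hypotheses hold at every step. The parameters converge, and the triples converge in $C^1(\T^n_{s_*+d})$. The limit has zero defect, which is the normal form. Cauchy's estimate gives the $C^2$ bounds on the strip $s_*$. Since $Q$ is $C^1$-close to the identity, $\Phi$ is an embedding.

The zero section of the normal form is Legendrian and carries the flow $\omega$. This gives the assertions about the graph. Differentiating the normal form in $z$ gives $\beta=H_z\circ K+D_\omega\log\rho$, and averaging gives the formula for $\beta$. Each step preserves reality and is continuous in the data, because the projections $\Pi$ depend only on $\omega$ and $j$. Uniform convergence completes the proof of Theorem~\ref{thm:main}.\qed

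\section{Resonance clusters and their directions}\label{sec:clusters}

In this section $\omega$ satisfies \eqref{eq:R} but is not admissible. Let $\exp_m$ be the $m$-fold iterate of $\exp$. A \emph{cluster of level $T$} is a nonempty set $S\subset\Z^n$ such that
\begin{equation}\label{eq:cluster}
 e^{-2T}<k\cdot\omega\leqslant e^{-T},\quad T\leqslant|k|\leqslant4T^2,\quad k\in S .
\end{equation}
By \eqref{eq:R}, $\min_S|k|/T\to\infty$ as $T\to\infty$.

Given clusters $S_j$ of levels $T_j$ and a subset $\Gamma$ of the unit sphere, define the \emph{capacity} $\operatorname{cap}\Gamma\in[0,\infty]$. It is the infimum of the $\delta$ for which there are $j_0$ and seminorms $\delta|\cdot|\geqslant P_{j_0}\geqslant P_{j_0+1}\geqslant\cdots$ with
\[
 P_j(k)\leqslant P_{j-1}(k)-T_j\quad\text{whenever } j>j_0,\ k\in S_j,\ k/|k|\in\Gamma .
\]
The capacity is monotone. It is finitely subadditive, because seminorms can be added.

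\begin{lemma}\label{lem:clusters}
For every $m\geqslant1$ there are clusters $S_j$ with $T_{j+1}\geqslant\exp_m(T_j)$ for which the whole sphere has positive capacity.
\end{lemma}

\begin{proof}
Define the cost of a set of pairs $(t,k)$ as the infimum of the $\delta$ in Definition~\ref{def:adm} when \eqref{eq:adm} is imposed only on those pairs. The cost is finitely subadditive, and the set of all pairs with $k\in\cR_t$ has positive cost. The pairs with $|k|\geqslant t^2$ have cost zero, as $N_t(k)=|k|\sum_{i\geqslant t}i^{-2}$ shows.

For a power of two $T$, let $S(T)$ be the set of all $k$ satisfying \eqref{eq:cluster}. For large $t$, each remaining pair has $\pm k\in S(T)$ for some $T$ with $\sqrt T<t<2T$. List the levels with $S(T)\ne\varnothing$ in increasing order.

Take $n$ of these levels $T^{(1)},\dots,T^{(n)}$ with $T^{(i+1)}\geqslant4T^{(i)}$, and $k_i\in S(T^{(i)})$. Put $L=4(T^{(n)})^2$. We claim that
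\begin{equation}\label{eq:sparse}
 e^{T^{(1)}}\leqslant CL^{n-1}.
\end{equation}
If the $k_i$ are independent, Cramer's rule gives $|\omega|\leqslant CL^{n-1}e^{-T^{(1)}}$. Otherwise they satisfy an integer relation with coefficients at most $CL^{n-1}$. If $i$ is the first index with a nonzero coefficient, taking the product with $\omega$ gives $e^{-2T^{(i)}}\leqslant CL^{n-1}e^{-4T^{(i)}}$. Both cases imply \eqref{eq:sparse}.

Thus advancing $2n$ places in the list replaces a large level $T$ by one that is at least $e^{T/2n}$. Split the list into residue classes modulo $2n(m+1)$. Each class eventually has the required growth, and the pairs attached to some class have positive cost.

Suppose that the sphere had capacity zero for that class. Interpolate linearly from $2P_{j-1}$ to $2P_j$ on the disjoint time intervals $\lfloor\sqrt{T_j}\rfloor\leqslant t\leqslant2T_j$. This gives \eqref{eq:adm} for all pairs of the class, with $\delta$ arbitrarily small. That contradicts the positivity of their cost.
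\end{proof}

\begin{lemma}\label{lem:directions}
For these clusters there are independent unit vectors $\nu_1,\dots,\nu_{n'}$, $n'\geqslant1$, and $c_0>0$ with the following property. Let $\Gamma_i$ be the set of unit vectors that are positive multiples of
\[
 \nu_i+\sum_{l\leqslant n',\,l\ne i}c_l\nu_l\quad\text{for some } c_l \text{ with }\sum|c_l|<1/100 .
\]
Then every open subset of the sphere containing some $\Gamma_i$ has capacity at least $c_0$.
\end{lemma}

\begin{proof}
Let $\operatorname{cap}^*\Gamma$ be the infimum of the capacities of the open sets containing $\Gamma$. It is monotone and finitely subadditive. Choose a subspace of minimal dimension whose unit sphere $\Sigma$ has $\operatorname{cap}^*\Sigma>0$. Call a point of $\Sigma$ essential if all its neighborhoods in $\Sigma$ have positive $\operatorname{cap}^*$.

Suppose that the essential points lie in a proper subspace. By minimality they are contained in open sets of arbitrarily small capacity. The rest of $\Sigma$ is then compact and is covered by finitely many sets with $\operatorname{cap}^*=0$. This gives $\operatorname{cap}^*\Sigma=0$, a contradiction. So we can choose a basis $\nu_1,\dots,\nu_{n'}$ of essential points, and take $0<c_0\leqslant\min_i\operatorname{cap}^*\Gamma_i$.
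\end{proof}

\section{Extension across a cluster}\label{sec:extension}

Throughout this section we assume \eqref{eq:R}. Fix a basis $\nu_1,\dots,\nu_n$ with a distinguished element $\nu=\nu_1$, and the box
\[
 \cB=\{y:|\nu_l\cdot y|\leqslant1,\ 1\leqslant l\leqslant n\}.
\]
Let $a$ satisfy $\nu\cdot a=1$ and $\nu_l\cdot a=0$ for $l>1$. A vector $k$ is \emph{steep} if
\[
 k=(k\cdot a)\Bigl(\nu+\sum_{l>1}c_l\nu_l\Bigr),\quad k\cdot a>0,\quad \sum|c_l|<1/100 .
\]
A \emph{prism} is the intersection of $\cB$ with finitely many slabs $\{|k\cdot y|\leqslant L_k\}$, where each $k$ is steep and $L_k\geqslant0.4\,k\cdot a$. It contains $0.4a$ and $\cB\cap\{|\nu\cdot y|\leqslant0.3\}$.

Fix a prism $\cD$ and a cluster $S$ of level $T$ consisting of steep vectors. Put $\sigma=T^{-1/4}$ and
\[
 \cD'=\{y\in\cD:|k\cdot y|\leqslant|k|_\cD-T/2,\ k\in S\},\quad
 \cD^+=\cD\cap\{\nu\cdot y\geqslant-0.2\}.
\]
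Constants $C$ depend only on $\omega$ and $\cB$, and $T$ is large in terms of these data. In particular $k\cdot a\geqslant100T$ on $S$. A quantity is \emph{tame} if it is at most $\exp_m(T)$ for some $m$ depending only on $n$. The letter $A$ denotes tame constants, which may change from line to line.

\begin{proposition}\label{prop:step}
There is $m=m(n)$ such that the following holds for large $T$, with $\eta=1/\exp_m(T)$. Let $Y$ be a real holomorphic field on $\T_{\cD'}$ with $|Y-\omega|\leqslant\eta$. Then there are a real holomorphic field $X$ on $\T_{(1-4\sigma)\cD}$ and a real holomorphic map $\psi$ on $\T_{\cB/10}$ such that
\[
 X=\psi^*Y,\quad |X-\omega|\leqslant e^{-T/4},\quad |\psi-\id|\leqslant e^{-T/2}.
\]
Moreover $\psi=\Xi\circ h^{-1}\circ\varphi$. Here $h$ is the model map of Lemma~\ref{lem:model}, $\varphi$ is holomorphic on $\T_{(1-4\sigma)\cD^+}$, and $\Xi$ is holomorphic on the tube over the set $U_0$ defined in \eqref{eq:U}. They satisfy $|\varphi-\id|\leqslant e^{-T/2}$ and $|\Xi-\id|\leqslant\eta^{1/2}$.
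\end{proposition}

\subsection{A model with positive coefficients}

Put $\kappa=\max_Sk\cdot a\leqslant CT^2$ and
\[
 \tau_k=e^{-T/2-|k|_\cD},\quad \mathbf f(y)=\sum_{k\in S}\tau_ke^{k\cdot y},\quad
 X^+(\theta)=\omega+a\,\mathbf f(-i\theta).
\]
This field is entire but not real, and $|X^+-\omega|\leqslant e^{-T/3}$ on $\T_\cD$. Define $\bb_0=0$ and
\[
 \bb_{j+1}(y)=\int_0^\infty\mathbf f\bigl(y-s\omega+a\,\bb_j(y-s\omega)\bigr)\,ds,
 \quad\text{so that}\quad \bb_1(y)=\sum_{k\in S}\frac{\tau_k}{k\cdot\omega}e^{k\cdot y}.
\]
Each $\bb_j$ is a series in the functions $e^{\ell\cdot y}$, where $\ell$ runs over the semigroup generated by $S$. The coefficients are nonnegative, increase with $j$, and are eventually constant. Every such $\ell$ is steep and has $\ell\cdot\omega>0$. Let $\bb=\sum b_\ell e^{\ell\cdot y}\in(0,\infty]$ be the limit, and put
\[
 \mathcal U=\{\bb<\infty\},\quad \bh(y)=y+a\,\bb(y),\quad h(\theta)=\theta+ia\,\bb(-i\theta).
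\]
Thus $h(iy)=i\bh(y)$ and $|\bb(-i\theta)|\leqslant\bb(\im\theta)$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item[(a)] We have $\bb_1\leqslant\bb$, and $\bb\leqslant3\bb_1$ wherever $\bb_1\leqslant1/(3\kappa)$.
\item[(b)] The set $\mathcal U$ is open and $\bh:\mathcal U\to\R^n$ is a homeomorphism. The map $h$ is holomorphic and injective on $\T_{\mathcal U}$, and $h^*X^+=\omega$. Where $\bb(\im\theta)\leqslant1$, the matrix $(Dh)^{-1}$ and the derivatives of $h$ up to order four are tame.
\item[(c)] We have $\bb(y)\leqslant e^{-T}$ if $\nu\cdot y\leqslant0.3$ and $|\nu_l\cdot y|\leqslant2$ for $l>1$. We have $\bb(y)\leqslant0.05$ if $\bh(y)\in\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\bb_j(y-s\omega)\leqslant\bb_j(y)$, we have $\bb_{j+1}\leqslant e^{\kappa\bb_j}\bb_1$. This shows that each $\bb_j$ is finite, and it gives (a) by induction.

For (b), differentiate $D_\omega\bb_{j+1}=\mathbf f(y+a\bb_j)$ along $a$. With $J_j=1+\partial_a\bb_j$, we get
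\[
 D_\omega J_{j+1}\leqslant\kappa\,(D_\omega\bb_{j+1})J_j\leqslant\kappa\,(D_\omega\bb_{j+1})J_{j+1}.
\]
Integration along $y-s\omega$ gives $J_{j+1}\leqslant e^{\kappa\bb_{j+1}}$. Steepness gives $|D\bb_j|\leqslant C\partial_a\bb_j$. Hence $e^{-\kappa\bb_j}$, and so $e^{-\kappa\bb}$, is $C\kappa$-Lipschitz on $\R^n$.

It follows that $\mathcal U$ is open, and that $\bh$ increases continuously from $-\infty$ to $+\infty$ on the part in $\mathcal U$ of each line parallel to $a$. So $\bh$ is a continuous bijection, hence a homeomorphism. It also follows that $\bb\leqslant2$ within distance $1/A$ of $\{\bb\leqslant1\}$. Cauchy's estimate then bounds the derivatives of $h$.

The identity $D_\omega\bb=\mathbf f\circ\bh$ means that $Dh\,\omega=X^+\circ h$. Thus $s\mapsto h(\theta-is\omega)$, $s\geqslant0$, is an orbit of $-iX^+$. It is asymptotic to $\theta-is\omega$, so $h(\theta)$ determines $\theta$. Liouville's formula along this orbit gives $\bigl|\log|\det Dh|\bigr|\leqslant\kappa\,\bb(\im\theta)$. This proves (b).

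For (c), suppose first that $k\cdot y\leqslant|k|_\cD-3T$ for all $k\in S$. Then $\bb_1(y)\leqslant\#S\,e^{-3T/2}$, so $\bb(y)\leqslant e^{-T}$ by (a). This covers the first assertion, where $k\cdot y\leqslant0.32\,k\cdot a$ while $|k|_\cD\geqslant0.4\,k\cdot a$. If instead $k\cdot y>|k|_\cD-3T$ for some $k\in S$, then $\bh(y)\in\cD$ forces $(k\cdot a)\bb(y)\leqslant3T$.
\end{proof}

Let $\mathsf p$ be the gauge of $\cD^+$. It is $C$-Lipschitz. By the definition of a prism, it is nondecreasing along $a$ where $\nu\cdot y\geqslant0.05$ and $|\nu_l\cdot y|\leqslant2$ for $l>1$. Let $\mathsf p_T$ be its convolution with a mollifier of radius $1/T$, and set
\[
 \varrho(x+iy)=T\bigl(\mathsf p_T(y)-1+\sigma\bigr)+\sum_l(\nu_l\cdot y)^2-\frac1T\sum_l(1-\cos x_l).
\]
The Levi form of $\varrho$ is at least $1/C$. On bounded sets, $\varrho=T(\mathsf p-1+\sigma)+O(1)$ and its derivatives up to order four are at most $T^C$. Put
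\begin{equation}\label{eq:U}
 F_0(y)=\varrho(i\bh(y)),\quad U=\{F_0<3\},\quad U_0=\{F_0<-2\}.
\end{equation}
By Lemma~\ref{lem:model}, the sublevel sets of $F_0$ are connected and relatively compact in $\mathcal U$. We have $\bh(U)\subset(1-\sigma/2)\cD^+$. Also
\begin{equation}\label{eq:U0}
 \{y\in(1-\tfrac32\sigma)\cD^+:\bb(y)\leqslant1/T\}\subset U_0,\quad
 \T_{(1-\frac32\sigma)\cD^+}\subset\{\varrho<-2\}.
\end{equation}

\begin{lemma}\label{lem:ridge}
We have $U\subset\cD'$, and $\varrho(h(x+iy))\leqslant F_0(y)$ for all $y\in\overline U$ and $x\in\T^n$.
\end{lemma}

\begin{proof}
Let $y\in\overline U$. If $\nu\cdot y\geqslant0.2$, then $\mathsf p(y)\leqslant\mathsf p(\bh(y))$ by monotonicity. Otherwise $\bb(y)\leqslant e^{-T}$. In both cases $y\in\cD^+$. Next, $\bb_1(y)\leqslant1$ gives $k\cdot y\leqslant|k|_\cD-T/2$ for $k\in S$. The same bound holds for $-k\cdot y$, which is at most $0.21\,k\cdot a$. Hence $U\subset\cD'$.

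If $\nu\cdot y\geqslant0.2$, then $\im h(x+iy)$ lies on the segment from $y-a\bb(y)$ to $\bh(y)$. The function $\varrho(i\,\cdot)$ increases along this segment. Since $\varrho(\theta)\leqslant\varrho(i\im\theta)$, the inequality follows.

If $\nu\cdot y<0.2$, consider $x\mapsto\varrho(h(x+iy))-\varrho(x+iy)$. It is even, because $h(-\bar\theta)=-\overline{h(\theta)}$. By Lemma~\ref{lem:model}(c), its $C^2$ norm is at most $T^Ce^{-T}$. So it exceeds its value at $0$ by at most $T^Ce^{-T}|x|^2$, where $|x|$ is the distance to $0$ in $\T^n$. This is absorbed by $\varrho(x+iy)\leqslant\varrho(iy)-|x|^2/(CT)$.
\end{proof}

\subsection{Two families of domains}

By Lemma~\ref{lem:ridge}, each invariant torus of the model touches a level set of $\varrho$ from inside, at $x=0$. We widen this contact into an open window, and make the flow point inward on the rest of the boundary.

Until the end of Section~\ref{sec:nonlinear} we identify $\T_U$ with its image under $h$, and we write $x+iy$ for the coordinate of $\T_U$. In this coordinate $X^+=\omega$. We set $|x|=\infty$ outside the image. Changing between the two coordinates costs only tame factors. Let $\mathcal O=\{\varrho<2\}$.

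The function $G=F_0-\varrho$ is nonnegative and vanishes on $\{x=0\}$. Hence $G\leqslant A|x|^2$ and $|dG|\leqslant A|x|$, and the Hessian of $G$ is nonnegative at $x=0$. The Levi form of $F_0$ does not depend on $x$, so it is at least $1/A$ everywhere.

Choose $\delta_1=1/A$ such that $G\leqslant1/2$ for $|x|\leqslant\delta_1$. Then $\mathcal O\cap\{|x|\leqslant\delta_1\}$ is closed in $\mathcal O$, because $F_0=3$ on $\partial U$. Let $\chi_0$ be a slowly varying function of $\log|x|$, with values in $[0,1]$, which vanishes for $|x|\geqslant\delta_1$ and equals $1$ for $|x|\leqslant6\delta$. With $1/\delta$ tame, we can make $|x||d\chi_0|+|x|^2|d^2\chi_0|$ smaller than the inverse of any given tame constant. The Levi form of $\varrho+\chi_0G$ then differs arbitrarily little from a convex combination of those of $\varrho$ and $F_0$. So we may assume that it is at least $1/A$ on $\mathcal O$.

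Let $P$ be the multiple of $\prod_l\cos^{2N}(x_l/2)$ with average one. For a tame $N$, we have $P\leqslant1/2$ when $|x|\geqslant\delta/2$. Solve $D_\omega E=2(P-1)$, adding a constant so that $E\geqslant0$. By \eqref{eq:R}, $E$ has tame $C^3$ norm, and $D_\omega E\leqslant-1$ for $|x|\geqslant\delta/2$.

For $1\leqslant i\leqslant4$, let $\chi_i(x)\in[0,1]$ be a cutoff with tame derivatives, equal to $0$ for $|x|\leqslant i\delta$ and to $1$ for $|x|\geqslant(i+\frac12)\delta$. With small constants $\gamma,d>0$, put
\[
 F=F_0+\gamma E\ \text{ on }\T_U,\qquad \tilde\varrho=\varrho+\chi_0(F-\varrho)\ \text{ on }\mathcal O,
\]
and, for $c\leqslant3/2$,
\[
 V_c=\{F+d\chi_2<c\},\quad V_c'=\{F<c\},\quad
 \Omega_c=\{\tilde\varrho<c\},\quad \Omega_c'=\{\tilde\varrho-d(1-\chi_3)<c\}.
\]
We choose $\gamma$, then a time $s_1$, then $d$, all with tame inverses, so that the following hold.
\begin{itemize}
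\item We have $\gamma E+d\leqslant1/10$, and $\tilde\varrho$ and $\tilde\varrho-d(1-\chi_3)$ are plurisubharmonic.
\item For a field $X$ with $\|X-X^+\|_{C^1}\leqslant1/A$, the real flow moves $x$ by less than $\delta/2$ in time $s_1$. On $\{|x|\geqslant\delta/2\}$ it satisfies $XF\leqslant-\gamma/2$ and $X(F+d\chi_2)\leqslant0$.
\item We have $d\leqslant\gamma s_1/2$.
\end{itemize}
Then $\Omega_c$ and $\Omega_c'$ are pseudoconvex. Since $\varrho\leqslant\tilde\varrho\leqslant F$, we have, for $|c|\leqslant1$,
\[
 V_c\subset V_c'\subset\Omega_c\subset\Omega_c',\quad V_{c+d}\subset\Omega_c'.
\]
The definitions also give the coincidences
\begin{equation}\label{eq:coincide}
 \begin{aligned}
 V_c&=\Omega_c &&\text{on } |x|\leqslant2\delta, &\qquad V_c'&=\Omega_c &&\text{on } |x|\leqslant6\delta,\\
 V_{c+d}&=V_c' &&\text{on } |x|\geqslant2.5\delta, & V_c'&=\Omega_c' &&\text{on } 3.5\delta\leqslant|x|\leqslant6\delta .
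 \end{aligned}
\end{equation}
Lowering $c$ by $\varsigma$ creates a margin of at least $\varsigma/A$ in each family.

\subsection{The linear equation}

We use H\"ormander's theorem \cite[Theorem~2.2.3]{Hormander} in the following form. On a bounded pseudoconvex open subset of $\C^n$, every $\bar\partial$-closed $(0,1)$-form $f\in L^2$ equals $\bar\partial v$ for some $v$ with $\|v\|_{L^2}\leqslant C\|f\|_{L^2}$, where $C$ depends only on the diameter. It applies to $\Omega_c$ and $\Omega_c'$ in the coordinates $e^{i\theta_l}$, componentwise for vector fields.

\begin{lemma}\label{lem:gain}
Let $|c|\leqslant1$. Let $X$ be holomorphic on $\Omega_c$ with $\|X-X^+\|_{C^1}\leqslant1/A$, and let $w$ be a holomorphic field on $V_c$ with $|w|\leqslant1$. Then
\begin{equation}\label{eq:linear}
 w=[X,u]+g+w'\quad\text{on }V_c,
\end{equation}
where $u,g,w'$ are holomorphic on $V_c,\Omega_c,V_{c+d}$, respectively. They satisfy $|w'|\leqslant A$ on $V_{c+d/2}$ and
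\begin{equation}\label{eq:linbound}
 \|u\|_{C^1(V_{c-\varsigma})}+\|g\|_{C^1(\Omega_{c-\varsigma})}\leqslant A\varsigma^{-n-2},\quad 0<\varsigma<1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi^t$ be the real flow of $X$. For $0\leqslant t\leqslant s_1$, an orbit starting in $\{|x|\geqslant\delta\}$ stays in $V_c'$ if it starts there, and likewise for $V_c$. Moreover $\phi^{s_1}$ maps $V_c'\cap\{|x|\geqslant\delta\}$ into $\{F<c-d\}\subset V_c$. Therefore
\[
 I=\int_0^{s_1}(\phi^t)^*w\,dt,\qquad \tilde w=(\phi^{s_1})^*w
\]
are holomorphic and tame on $V_c\cap\{|x|>\delta\}$ and $V_c'\cap\{|x|>\delta\}$, respectively. They satisfy $[X,I]=\tilde w-w$.

By \eqref{eq:coincide}, the form $I\,\bar\partial\chi_1$ extends by zero to a closed form on $\Omega_c$. Likewise $\tilde w\,\bar\partial\chi_4$ extends by zero to a closed form on $\Omega_c'$. Solve
\[
 \bar\partial v_1=I\,\bar\partial\chi_1\ \text{ on }\Omega_c,\qquad
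 \bar\partial v_2=\tilde w\,\bar\partial\chi_4\ \text{ on }\Omega_c'
\]
with tame $L^2$ bounds. Then $u=v_1-\chi_1I$ is holomorphic on $V_c$, and $w'=\chi_4\tilde w-v_2$ is holomorphic on $V_{c+d}$. On $V_c$, the holomorphic field $g=w-[X,u]-w'$ equals
\[
 (1-\chi_1)w+(X\chi_1)I+(\chi_1-\chi_4)\tilde w+v_2-[X,v_1].
\]
By \eqref{eq:coincide}, every term is defined on all of $\Omega_c$, the first three by extension by zero. On $\{|x|>1.5\delta\}$ the field $v_1$ is holomorphic, and the expression reduces to $(1-\chi_4)\tilde w+v_2-[X,v_1]$. Its $\bar\partial$ vanishes there. This open set and $V_c$ cover $\Omega_c$, so $g$ is holomorphic on $\Omega_c$.

The bounds follow from the mean value property, with a smooth radial kernel of radius $\varsigma/A$. For the term $[X,v_1]$ we integrate by parts once.
\end{proof}

\begin{lemma}\label{lem:small}
If $-1\leqslant c\leqslant0$, then, after enlarging $A$, one can achieve \eqref{eq:linear} and \eqref{eq:linbound} with $w'$ holomorphic on $V_c$ and $|w'|\leqslant1/4$.
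\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:gain} once with $X$. Then apply it to the successive remainders with $X^+$ in place of $X$, at the levels $c+d/2,c+d,\dots$, until the remainder $w''$ is bounded on $V_{1/2}$. This takes a tame number of steps, so all bounds stay tame. The new fields $u$ and $g$ have tame $C^1$ norms on $V_c$ and $\Omega_c$, because they are defined at higher levels.

The set $V_{1/2}$ contains the tube over the connected set $\{F_0<0.4\}$, while $V_c$ lies in the tube over $\{F_0<0\}$. On the real torus $(Dh)^{-1}$ is close to the identity. Hence there is a constant field $g_0$ on $\Omega_c$, of tame size, such that $w''-h^*g_0$ has zero average.

The two tubes are separated by a margin $1/A$. So on $V_c$ the field $w''-h^*g_0$ is within $1/8$ of a zero-average trigonometric polynomial of tame degree. By \eqref{eq:R}, that polynomial equals $D_\omega u''=[X^+,u'']$ with $u''$ tame in $C^1$.

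Finally replace $X^+$ by $X$ in all these brackets. The error is at most $A\|X-X^+\|_{C^1}$. It is below $1/8$ once the hypothesis on $X$ is strengthened by a tame factor.
\end{proof}

\subsection{The nonlinear equation}\label{sec:nonlinear}

\begin{lemma}\label{lem:nonlinear}
Let $\eta=1/\exp_m(T)$ with $m=m(n)$ large, and let $Y$ be holomorphic on $\T_U$ with $|Y-\omega|\leqslant\eta$. There are a holomorphic field $\widehat X$ on $\{\varrho<-2\}$ and a holomorphic map $\Xi$ on $\T_{U_0}$ such that
\[
 h^*\widehat X=\Xi^*Y,\quad |\widehat X-X^+|\leqslant\eta^{1/2},\quad |\Xi-\id|\leqslant\eta^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\eta_i=2^{-i}\eta$, $\varsigma_i=\eta_i^{1/(4n+20)}$, $c^{(0)}=0$ and $c^{(i+1)}=c^{(i)}-2\varsigma_i$. These levels stay above $-1$. We construct $X_i$ on $\Omega_{c^{(i)}}$ and $Y_i$ on $V_{c^{(i)}}$ with $|Y_i-X_i|\leqslant\eta_i$, starting from $X^+$ and $Y$.

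Lemma~\ref{lem:small} gives $Y_i-X_i=[X_i,u_i]+g_i+w_i'$ with $|w_i'|\leqslant\eta_i/4$. Set
\[
 X_{i+1}=X_i+g_i,\quad Y_{i+1}=(\id+u_i)^*Y_i .
\]
Taylor's formula and \eqref{eq:linbound} give, on $V_{c^{(i+1)}}$,
\[
 |Y_{i+1}-Y_i+[X_i,u_i]|\leqslant A\varsigma_i^{-2n-6}\eta_i^2\leqslant\eta_i/4 .
\]
Hence $|Y_{i+1}-X_{i+1}|\leqslant\eta_{i+1}$. The $C^1$ norms of $u_i$ and $g_i$ on the new domains are at most $A\eta_i^{3/4}$. So $X_i$ always satisfies the hypothesis of Lemma~\ref{lem:small}. The fields $X_i$ converge on $\Omega_{-1}\supset\{\varrho<-2\}$. The maps $(\id+u_0)\circ\cdots\circ(\id+u_i)$ converge on $V_{-1}\supset\T_{U_0}$. The limits are $\widehat X$ and $\Xi$.
\end{proof}

\subsection{Restoring reality}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Since $U\subset\cD'$, Lemma~\ref{lem:nonlinear} applies to $Y$. Let $\Sigma=\cB\cap\{|\nu\cdot y|\leqslant0.2\}$. By Lemma~\ref{lem:model}(c) and \eqref{eq:U0}, the map $\Xi\circ h^{-1}=\id+w$ is holomorphic on $\T_{(1-2\sigma)\Sigma}$, with $|w|\leqslant Ce^{-T}$.

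We work in the Banach algebra with norm $\|v\|=\sum|v_\ell|e^{|\ell|_{(1-3\sigma)\Sigma}}$. By Cauchy's estimate, $\|\partial^\mu w/\mu!\|\leqslant T^{C+|\mu|}e^{-T}$ for every multi-index $\mu$. Thus on the ball $\|v\|\leqslant e^{-2T/3}$, the map $W(v)=w\circ(\id+v)$ has size and Lipschitz constant at most $T^Ce^{-T}$.

Write $v^*(\theta)=\overline{v(\bar\theta)}$. Let $\Pi^+$ retain the modes $e^{i\ell\cdot\theta}$ with $\ell\cdot a>0$, and one half of each mode with $\ell\cdot a=0$. The contraction principle solves
\[
 v=\Pi^+\bigl(W(v)^*-W(v)\bigr).
\]
Then $v-v^*=W(v)^*-W(v)$, so $v+W(v)$ is real. The modes of $v$ do not grow in the direction $a$. Hence $\varphi=\id+v$ is holomorphic on the tube over $(1-3\sigma)\Sigma+\R_+a$, with $|v|\leqslant e^{-2T/3}$. This set contains $(1-3\sigma)\cD^+$.

Put $X=\varphi^*\widehat X$ on $\T_{(1-4\sigma)\cD^+}$, and $\psi=\Xi\circ h^{-1}\circ\varphi=\id+v+W(v)$. Then $X=\psi^*Y$ on $\T_{\cB/10}$, so $X$ is real. By reflection it extends to $\T_{(1-4\sigma)\cD}$. The stated bounds follow from those for $X^+$, $\widehat X$, $v$ and $w$.
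\end{proof}

\section{Proof of the converse theorem}\label{sec:necessity}

\subsection{Two reductions}

The assertion about $X+c$ follows from the properties of $\Theta$. Suppose that $(X+c)\circ Q=DQ\,\omega$, and put $G=\Theta^{-1}$. Then
\[
 \frac d{dt}\,G(Q(\omega t))=\omega+DG\,c .
\]
The time average of the left side is $\omega$, while $c\cdot DG\,c\geqslant|c|^2/2$. Hence $c=0$. Then $G\circ Q-\id$ is constant along a dense orbit. So $Q$ is $\Theta$ composed with a translation, and is not analytic. The contact assertion follows, since for that Hamiltonian $\dot q=X(q)+\xi-\omega$.

If \eqref{eq:R} fails, a time change suffices, as in \cite{Fayad}. Choose $c>0$ and $k_j$ with $|k_{j+1}|\geqslant2|k_j|$ and $|k_j\cdot\omega|\leqslant e^{-c|k_j|}$. For small $\varepsilon'>0$, put
\[
 b=\varepsilon'\sum_je^{-\sqrt{|k_j|}}\sin(k_j\cdot\theta),\quad
 X=\frac{\omega}{1+D_\omega b},\quad \Theta=(\id+b\,\omega)^{-1}.
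\]
These have the required properties with $s=c/2$. From now on we assume \eqref{eq:R}.

\subsection{Shrinking boxes}

Take $m$ from Proposition~\ref{prop:step}, and apply Lemmas~\ref{lem:clusters} and~\ref{lem:directions}. Complete $\nu_1,\dots,\nu_{n'}$ to a basis. We use boxes $\{|\nu_l\cdot y|\leqslant W_l\}$, starting with equal widths so small that the box lies in $\BB_{c_0/5}$. The construction runs in stages, with $i$ going cyclically through $1,\dots,n'$. Each stage halves $W_i$.

In a stage, describe the current box by the basis $\nu_l/W_l$, with $\nu_i/W_i$ distinguished. Since $W_l\leqslant W_i$ for $l\leqslant n'$, the steep directions form an open set containing $\Gamma_i$. They therefore have capacity at least $c_0$. Discard clusters until the level is large in terms of this box and its dilates by factors in $[1,2]$.

Let $\mathcal C$ be the box. At each later cluster, keep only the steep vectors, and skip the cluster if there are none. Replace $\mathcal C$ by
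\[
 \{y\in\mathcal C:|k\cdot y|\leqslant|k|_{\mathcal C}-T_j/4,\ k\in S_j\}.
\]
This is a prism as long as all the new bounds are at least $0.4\,k\cdot a$. That cannot continue forever, since the seminorms $4|\cdot|_{\mathcal C}$ would then bound the capacity by $4c_0/5$. When a bound first drops below $0.4\,k\cdot a$, the new set lies in $\{|\nu_i\cdot y|\leqslant0.41W_i\}$. We replace it by the box with $W_i$ halved, and end the stage.

Renumber the clusters that were used as $S_1,S_2,\dots$. Let $\mathcal C_0$ be the initial box, $\mathcal C_j$ the set after step $j$, and $\cB_j$ the box of the stage containing step $j$. The inradii of $\mathcal C_j$ and $\cB_j$ tend to zero. The level $T_1$ can be taken arbitrarily large without changing $\mathcal C_0$. Put
\[
 \sigma_j=T_j^{-1/4},\quad \Lambda_j=\prod_{i\leqslant j}(1-4\sigma_i)^{-1}\leqslant2,\quad \cD_j=\Lambda_j\mathcal C_j .
\]
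At step $j$ we use the prism $\cD=\Lambda_j\mathcal C_{j-1}$. It satisfies
\begin{equation}\label{eq:nested}
 (1-4\sigma_j)\cD=\cD_{j-1},\quad \cD'\subset\cD_j .
\end{equation}

\subsection{The limiting field}

Fix $J$ and put $X_J=\omega$. Apply Proposition~\ref{prop:step} for $j=J,J-1,\dots,1$, with $Y=X_j$. This is possible by \eqref{eq:nested} and because $e^{-T_{j+1}/4}\leqslant1/\exp_m(T_j)$. For fixed $j$, the resulting fields and maps are bounded on domains that do not depend on $J$. By Montel's theorem and a diagonal argument we may let $J\to\infty$.

We obtain, for all $j\geqslant1$, real fields $X_{j-1}$ on $\T_{\cD_{j-1}}$ and maps $\psi_j$ with $X_{j-1}=\psi_j^*X_j$. All the bounds of Proposition~\ref{prop:step}, and its factorization of $\psi_j$, remain valid.

Cauchy's estimate gives $\|\psi_j-\id\|_{C^l(\T^n)}\leqslant C_lT_j^le^{-T_j/2}$ for every $l$. Hence $\psi_N\circ\cdots\circ\psi_{j+1}$ converges in $C^\infty$ as $N\to\infty$. The inverse $\Theta_j$ of the limit satisfies
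\begin{equation}\label{eq:Theta}
 \Theta_j^*X_j=\omega,\quad \Theta_j=\psi_j\circ\Theta_{j-1},\quad
 \|\Theta_j-\id\|_{C^1(\T^n)}\leqslant e^{-T_{j+1}/3}.
\end{equation}
We take $X=X_0$, $\Theta=\Theta_0$, and any $s$ with $\BB_s\subset\mathcal C_0$. Only the non-analyticity of $\Theta_0$ remains to be proved.

\subsection{The conjugacy is not analytic}

Say that $(j,r)$ is \emph{regular} if $\BB_r\subset\cD_j$ and $\Theta_j$ extends holomorphically to $\T^n_r$ with $|\Theta_j-\id|\leqslant1$.

\begin{lemma}\label{lem:regular}
Suppose that $(j-1,r)$ is regular and that $r$ is at least $1/200$ times the inradius of $\cB_j$. Then $(j,(1-3\sigma_j)r)$ is regular.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:extension} for step $j$, so that $1/C\leqslant r\leqslant C$. By \eqref{eq:Theta} and the three-lines theorem, $|\Theta_{j-1}-\id|\leqslant e^{-\sigma T/3}$ on $\T^n_{(1-\sigma)r}$. Therefore $\widetilde\Theta=\varphi\circ\Theta_{j-1}$ is holomorphic on the tube over
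\[
 \mathcal W=\BB_{(1-\sigma)r}\cap\{\nu\cdot y\geqslant-0.1\},
\]
and $|\widetilde\Theta-\id|\leqslant e^{-\sqrt T}$ there.

On the real torus, $\Xi\circ h^{-1}\circ\widetilde\Theta=\Theta_j=\id+O(\eta)$. Hence $\widetilde\Theta=h+O(\eta^{1/2})$ there. Compare the coefficients of $e^{-ik\cdot\theta}$ for $k\in S$. By steepness, $\mathcal W$ contains the point $(1-\sigma)rk/|k|$. We may assume $m\geqslant2$, so that $\eta^{1/2}\leqslant e^{-r|k|}$. We obtain
\[
 \frac{\tau_k}{k\cdot\omega}\leqslant b_k\leqslant Ce^{-(1-\sigma)r|k|}.
\]
Thus $\bb_1\leqslant C\,\#S\,e^{-\sigma rT}\leqslant e^{-\sqrt T}$ on $\BB_{(1-2\sigma)r}$.

This has two consequences. First, $|k\cdot y|\leqslant|k|_\cD-T/2$ on that ball for all $k\in S$, so the ball lies in $\cD'\subset\cD_j$. Second, $\bb\leqslant3e^{-\sqrt T}$ on the ball, by Lemma~\ref{lem:model}(a). By \eqref{eq:U0}, the map $\Xi\circ h^{-1}\circ\widetilde\Theta$ is then holomorphic and close to the identity on the tube over $\mathcal W\cap\BB_{(1-3\sigma)r}$. It extends $\Theta_j$, which is real. Reflection extends it to $\T^n_{(1-3\sigma)r}$.
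\end{proof}

Suppose that $\Theta_0$ is analytic. Choose $r>0$ so small that $\BB_{4r}\subset\cB_1/20$ and that $\Theta_0$ extends to $\T^n_r$, with $|\Theta_0-\id|\leqslant1/2$ and $|\im\Theta_0|\leqslant2r$. On $\T_{\cB_j/20}$ we have
\[
 |\im\psi_j(\theta)|\leqslant(1+e^{-T_j/3})|\im\theta| .
\]
So, as long as $\BB_{4r}\subset\cB_j/20$, the map $\Theta_j=\psi_j\circ\Theta_{j-1}$ extends to $\T^n_r$, with $|\Theta_j-\id|\leqslant1$ and $|\im\Theta_j|\leqslant3r$.

Let $j_0$ be the first index at which this inclusion fails. Then $\mathcal C_{j_0-1}\supset0.3\,\cB_{j_0}\supset\BB_r$, so $(j_0-1,r)$ is regular. For $j\geqslant j_0$ the inradius of $\cB_j$ is below $80r$. Since $\prod(1-3\sigma_j)\geqslant1/2$, Lemma~\ref{lem:regular} applies at every step $j\geqslant j_0$. It gives $\BB_{r/2}\subset\cD_j$ for all these $j$. But the inradius of $\cD_j$ tends to zero. This contradiction proves Theorem~\ref{thm:converse}.\qed

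\subsection{The equivalences}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Theorem~\ref{thm:main} gives (i)$\Rightarrow$(ii). Taking $R_0=0$ and $\varepsilon P=(X-\omega)\cdot p$ gives (ii)$\Rightarrow$(iii). Theorem~\ref{thm:converse} gives (iii)$\Rightarrow$(i).

Assume (i), and write the Hamiltonian in (iv) as $H_0+\varepsilon f$. For small $c\in\R^n$, apply Theorem~\ref{thm:main} with $\lambda=0$ and
\[
 R_0=H_0(c+p)-H_0(c)-DH_0(c)\cdot p,\quad P=f(q,c+p).
\]
The resulting $\xi(c)=\omega+O(\varepsilon)$ is continuous in $c$. Brouwer's theorem gives a solution of $DH_0(c)=\xi(c)$. For this $c$, the Legendrian graph projects to an invariant Lagrangian graph. Its translate by $c$ is the one required in (iv).

If (i) fails, take $H=X(q)\cdot p+|p|^2/2$, with $X$ from Theorem~\ref{thm:converse}. Let $p=\pi(q)$ be a graph as in (iv), and put $c=\av\pi$. The one-form $\pi$ is closed, and $H$ has a constant value $E$ on the graph. Both $X$ and $X+\pi$ are smoothly conjugate to $\omega$. Let $\mu_1$ and $\mu_2$ be their invariant probability measures, which have full support. Then $\int X\cdot\pi\,d\mu_1=\int(X+\pi)\cdot\pi\,d\mu_2=\omega\cdot c$, so
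\[
 \omega\cdot c+\tfrac12\int|\pi|^2\,d\mu_1=E=\omega\cdot c-\tfrac12\int|\pi|^2\,d\mu_2 .
\]
Thus $\pi=0$, and $X$ is analytically conjugate to $\omega$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:generic}
If $\omega$ is not admissible, a single generic perturbation $P=W(q)\cdot p$ already has no thresholds $\varepsilon_*,s_*,C$. Consider the Banach space of real fields $W$ that are holomorphic on $\T^n_{s/2}$ and continuous on its closure. Let $\mathcal F_N$ consist of those $W$ for which, whenever $|\varepsilon|\leqslant1/N$, the equation $(\omega+\varepsilon W+c)\circ Q=DQ\,\omega$ has a solution with $|c|\leqslant N$ and $|Q-\id|\leqslant N$ on $\T^n_{1/N}$. By Montel's theorem, $\mathcal F_N$ is closed.

Suppose that $\mathcal F_N$ contains a ball centered at a trigonometric polynomial $W_0$. Put $g=\id+\varepsilon D_\omega^{-1}(W_0-\av{W_0})$, and take $X$ from Theorem~\ref{thm:converse} within $\varepsilon^2$ of $\omega$. Then
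\[
 g_*X+\varepsilon\av{W_0}=\omega+\varepsilon\bigl(W_0+O(\varepsilon)\bigr).
\]
But $g_*X$ has the non-analytic linearization $g\circ\Theta$, which is $C^1$-close to the identity. For small $\varepsilon$ this contradicts the first reduction above. Trigonometric polynomials are dense, so $\mathcal F_N$ is nowhere dense. Baire's theorem gives the assertion.
\end{remark}

\section{Comparison with the Bruno condition}\label{sec:bruno}

We prove Proposition~\ref{prop:bruno}. Let $K(t)=\min\{|k|:k\in\cR_t\}$. The Bruno condition is
\[
 \sum_{i\geqslant0}2^{-i}\log^+\max_{0<|k|\leqslant2^i}|k\cdot\omega|^{-1}<\infty .
\]
The logarithm equals $\#\{t\geqslant0:K(t)\leqslant2^i\}$ up to a bounded error. So the condition is equivalent to $\sum_t1/K(t)<\infty$. In that case the seminorms $N_t(k)=|k|\sum_{i\geqslant t}1/K(i)$ prove admissibility.

\subsection{Two frequencies}

Let $n=2$ and let $v$ be a unit vector orthogonal to $\omega$. The direction of a shortest vector in $\cR_t$ is within $Ce^{-t}$ of $\pm v$. Hence \eqref{eq:adm} gives
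\[
 N_{t+1}(v)\leqslant N_t(v)-1/K(t)+C\delta e^{-t}.
\]
Summing proves the Bruno condition.

\subsection{Three or more frequencies}

Divide the positive integers into consecutive blocks of lengths $i=3,4,\dots$. For $j$ in the block of length $i$, put $\delta_j=1/(i^2\log i)$. Then $\sum_j\delta_j=\infty$, while the sum with one term from each block is finite.

We construct primitive vectors $k_j$, of rapidly increasing lengths $K_j$, and Diophantine vectors $\omega_j$. They will satisfy $k_j\cdot\omega_j=e^{-\delta_jK_j}$ and
\begin{equation}\label{eq:others}
 |\ell\cdot\omega_j|>\gamma e^{-|\ell|^{1/3}}
 \quad\text{for all }\ell\in\Z^n\setminus(\{0\}\cup\Z k_1\cup\dots\cup\Z k_j).
\end{equation}
Start with any Diophantine $\omega_0$ and a suitable $\gamma>0$.

Given $\omega_{j-1}$, choose a line in $\omega_{j-1}^\perp$ at angle at least $\pi/(2i)$ from the earlier vectors of the current block. This is possible because $n\geqslant3$. There are arbitrarily long primitive vectors within bounded distance of this line. To find one, make one coordinate a large prime and another coordinate not divisible by it. Let $k_j$ be such a vector. If it is long enough, the angles between the lines of the block are at least $1/i$.

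The hyperplane $\{k_j\cdot\omega'=e^{-\delta_jK_j}\}$ contains a disk of radius $1/K_j$ within distance $C/K_j$ of $\omega_{j-1}$. Since $\omega_{j-1}$ is Diophantine, there is $c>0$ such that \eqref{eq:others} persists on this disk for $|\ell|\leqslant K_j^c$, once $K_j$ is large. A longer $\ell\notin\Z k_j$ has a component of length at least $1/K_j$ orthogonal to $k_j$. It therefore excludes a proportion at most $CK_j^2e^{-|\ell|^{1/3}}$ of the disk. The sum of these proportions tends to zero as $K_j\to\infty$, and almost every point of the disk is Diophantine. So $\omega_j$ can be chosen.

If the $K_j$ grow fast enough, the limit $\omega$ satisfies the non-strict form of \eqref{eq:others}, and
\[
 \tfrac12e^{-\delta_jK_j}\leqslant k_j\cdot\omega\leqslant2e^{-\delta_jK_j}.
\]
It is nonresonant. We have $K(t)\leqslant K_j$ for $\delta_jK_j/2\leqslant t<\delta_jK_j-1$. Thus $\sum_t1/K(t)=\infty$, and $\omega$ is not Bruno.

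To prove admissibility, discard the pairs with $|k|\geqslant t^2$, which have cost zero as in Lemma~\ref{lem:clusters}. For large $t$, only multiples of the $k_j$ remain, at times $\sqrt{K_j}<t\leqslant\delta_jK_j+1$. These time intervals are disjoint.

Begin a block with a ball of radius $r\geqslant\delta/2$. During the $j$th interval, intersect with a slab $\{|k_j\cdot y|\leqslant L\}$, where $L$ starts at $rK_j$ and decreases by one at each step. This removes two caps of depth at most $2\delta_j$. For large $i$ we have $r(1-\cos(1/i))\geqslant2\delta_j$, so no cap contains the tip of another cap of the block. The support function at $k_j$ therefore equals $L$, and \eqref{eq:adm} holds for all multiples of $k_j$. At the end of the block, pass to the ball of radius $r-2\delta_j$.

The total loss of radius is the sum of $2/(i^2\log i)$ over the blocks used. It is below $\delta/2$ if we start with $\BB_\delta$ at a late enough block. Hence $\omega$ is admissible.\qed

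\end{document}
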